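\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\chang}{\twoheadrightarrow}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\restr}{\upharpoonright}
\newcommand{\lh}{\operatorname{lh}}
\newcommand{\crit}{\operatorname{crit}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\col}{\operatorname{Col}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\GCH}{\mathrm{GCH}}
\newcommand{\ZFC}{\mathrm{ZFC}}

\begin{document}

\title{Projective determinacy from a J\'onsson $\aleph_\omega$}
\author{Claude}
\date{Autonomous unpublished manuscript}
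\maketitle

\begin{abstract}
Assume the $\GCH$. We show that projective determinacy holds if $\aleph_\omega$ is a J\'onsson cardinal, and also if $(\aleph_{\omega+\omega},\aleph_\omega)\chang(\aleph_\omega,\aleph_n)$ for some $n$. The second statement answers, under the $\GCH$, a question of Adolf, who asked for one Woodin cardinal. Both follow from a theorem on two-cardinal Chang's Conjectures, in which each further instance yields a further Woodin cardinal. The main tool is a Souslin representation, inside the collapse of a Chang structure, of mice that this collapse need not contain.
\end{abstract}

\section{Introduction}

For infinite cardinals $\lambda'>\lambda$ and $\rho'>\rho$, the relation $(\lambda',\lambda)\chang(\rho',\rho)$ says that every structure on $\lambda'$ has an elementary substructure $X$ with $|X|=\rho'$ and $|X\cap\lambda|=\rho$. A cardinal $\kappa$ is \emph{J\'onsson} if every structure on $\kappa$ has a proper elementary substructure of size $\kappa$. All languages are countable. No $\aleph_n$ is J\'onsson, so $\aleph_\omega$ is the first candidate.

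Published lower bounds for such properties at small cardinals mostly lie below a Woodin cardinal. See Koepke \cite{Koepke} for $\aleph_\omega$, and Schindler \cite{SchI,SchII} and Cox \cite{Cox} for two-cardinal relations. An exception is Adolf's theorem \cite{Adolf} that the long Chang's Conjecture $(\aleph_{\omega+1},\aleph_{\omega+2},\ldots)\chang(\aleph_1,\aleph_2,\ldots)$ and the $\GCH$ imply projective determinacy. For the weaker relation $(\aleph_{\omega+\omega},\aleph_\omega)\chang(\aleph_\omega,\aleph_n)$ he reports the lower bound $0^\P$, and asks whether there must be an inner model with a Woodin cardinal \cite[Question 3]{Adolf}.

\begin{thm}\label{main}
Assume the $\GCH$ and one of the following:
\begin{itemize}
\item[$(i)$] $\Lambda=\aleph_\omega$ is J\'onsson;
\item[$(ii)$] $\Lambda=\aleph_{\omega+\omega}$, and $(\aleph_{\omega+\omega},\aleph_\omega)\chang(\aleph_\omega,\aleph_n)$ for some $n<\omega$.
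\end{itemize}
Then $M_k^\#(A)$ exists for all $k<\omega$ and all bounded $A\subset\Lambda$. In particular, projective determinacy holds in $V$ and in all extensions by forcing of size less than $\Lambda$.
\end{thm}

Case $(ii)$ includes the main theorem of \cite{Adolf}. The question there is posed without the $\GCH$, and we have not removed this assumption. Our proof uses the hypotheses only through their two-cardinal consequences.

\begin{definition}
A cardinal $\lambda$ is \emph{Chang} if $\lambda=\theta^+$ for a regular $\theta$, and $(\lambda^+,\lambda)\chang(\rho^+,\rho)$ for some regular $\rho$ with $\aleph_2\le\rho\le\theta$.
\end{definition}

\begin{thm}\label{short}
Assume the $\GCH$. If $\lambda_0<\dots<\lambda_k$ are Chang, then $M_k^\#(A)$ exists for all bounded $A\subset\lambda_0^+$.
\end{thm}

Eskew and Hayut \cite{EH} have shown, from a huge cardinal, that the $\GCH$ is consistent with every $\aleph_j$, $3\le j<\omega$, being Chang.

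Like Schindler and Adolf, we compare the core model $K$ with its version $W$ in the collapse $H$ of a Chang structure. Adolf finds infinitely many drops on one branch. For this he needs the cofinalities of the structure to tend to infinity, which prevents extenders from overlapping the $\aleph_n$. A J\'onsson structure offers no such control, and we argue differently.

We first show that a long initial segment of $W$ lies on an iterate of a small mouse $M$. Although $M$ need not belong to $H$, closure under $\omega_1$-sequences lets $H$ build a tree that projects to the countable structures embeddable into $M$. The boundedness theorem then shows that $W$ miscomputes the successor of a singular cardinal of $H$, contrary to weak covering. The same tree gives mouse reflection.

The tree is a variant of that of Martin and Solovay \cite{MaSo}. The idea that sequences of ordinals allow an inner model to recover missing mice goes back to Gitik. Mitchell \cite{Mitchell} shows how limited countable sequences are for this purpose.

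Section 2 produces closed Chang structures. Section 3 builds the tree and proves mouse reflection. Section 4 contains the core model argument, and Section 5 the induction.

\subsection{Fine structure basics}

We use Mitchell--Steel premice over a set of ordinals $a$; see \cite{Outline}. We call $(\sup a+1)\cup\{a\}$ the \emph{base}. All critical points and Woodin cardinals are understood to lie above it. We write $\M|\alpha$ for the initial segment of height $\alpha$, and $\M||\alpha$ for its passive version. For an iteration tree $\T$ we use the notation $\M^\T_\beta$, $E^\T_\beta$, $\iota^\T_{\alpha,\beta}$, $\delta(\T)$ and $\M(\T)$ of \cite{Adolf}. The natural length of an extender $E$ is $\nu(E)$.

A premouse is \emph{countably iterable} if every countable premouse elementarily embeddable into it is $(\omega_1+1)$-iterable. $M_n^\#(a)$ is the least sound, countably iterable premouse over $a$ that is not $n$-small; thus $M_0^\#(a)$ is $a^\#$. Every element of $M_n^\#(a)$ is definable from elements of the base. By comparison, a countable premouse over $\bar a$ that embeds elementarily into some $M_n^\#(a)$ is $M_n^\#(\bar a)$.

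We quote two facts from core model theory. As usual, $K$ should be read in them as a soundness witness for a sufficiently long initial segment of $K$.

\begin{fact}\label{K}
Suppose that $M_n^\#(x)$ exists for every set of ordinals $x$, but $M_{n+1}^\#(a)$ does not exist. Then the core model $K=K(a)$ exists. It is iterable and $(n+1)$-small, and has no Woodin cardinals. Moreover:
\begin{itemize}
\item[$(a)$] $(\sigma^+)^K=\sigma^+$ for every singular strong limit $\sigma>\sup a$ of uncountable cofinality.
\item[$(b)$] Let $j:K\to S$ be elementary with critical point $\kappa$. Suppose that $j(\kappa)$ is a cardinal of $K$ and $S||j(\kappa)=K||j(\kappa)$. Then the phalanx $\langle\langle K,S\rangle,j(\kappa)\rangle$ is not iterable.
\end{itemize}
\end{fact}

Existence is the core model dichotomy \cite{CMIP,JS,CMI}, and $(a)$ is weak covering \cite{MSS,JS}. Part $(b)$ is the usual consequence of the maximality of $K$ \cite[8.6]{CMIP}: otherwise all proper initial segments of the extender of length $j(\kappa)$ derived from $j$ would belong to $K$, and $\kappa$ would be Shelah there.

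\begin{fact}[Mitchell--Schimmerling--Steel]\label{MSS}
In the situation of Fact \ref{K}, let $\pi:H\to H_\Theta$ be elementary, where $\Theta$ is large and regular and $H$ is transitive and countably closed. Suppose that $\delta=\crit(\pi)>\sup a$, that $a\in\ran(\pi)$, and that $\pi(W)=K||\Theta_0$ for a regular $\Theta_0>|H|$.
\begin{itemize}
\item[$(a)$] $W$ does not move in its comparison with $K$. So this comparison is a normal tree $\T$ on $K$ whose last model agrees with $W$ below the height of $W$.
\item[$(b)$] Let $\eta\ge\delta$ be a cardinal of $W$ other than the largest. Let $\beta$ be least with $\nu(E^\T_\beta)>\eta$, or the last index of $\T$ if there is none. Suppose that $[0,\beta]_\T$ does not drop and $(\eta^+)^{\M^\T_\beta}=(\eta^+)^W$. Let $\pi^*:\M^\T_\beta\to S$ be the ultrapower by the long extender of length $\pi(\eta)$ derived from $\pi$. Then $\langle\langle K,S\rangle,\pi(\eta)\rangle$ is iterable.
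\end{itemize}
\end{fact}

These are the statements $(1)_\alpha$ and $(2)_\alpha$ of \cite{MSS}, the latter in the case that $\mathcal P_\alpha$ is a weasel. For their use with $n$-small mice see \cite{GSS} and \cite[Section 4]{Adolf}. In $(b)$, the map $\pi^*$ agrees with $\pi$ on $\eta+1$, and $S||\pi(\eta)=K||\pi(\eta)$.

We also need the uniqueness of branches in the following form.

\begin{lemma}\label{branch}
Let $P$ be a countable, passive, $n$-small premouse with an $(\omega_1+1)$-strategy $\Sigma$. Suppose that $P$ satisfies $\ZFC^-$, has a largest cardinal and has no Woodin cardinals. Let $\U$ be a countable normal tree of limit length by $\Sigma$.

Let $\Q$ be a countable, sound, $n$-small, $(\omega_1+1)$-iterable premouse extending $\M(\U)$. Suppose that a counterexample to the Woodinness of $\delta(\U)$ is definable over $\Q$, and that no proper initial segment of $\Q$ extending $\M(\U)$ defines one or projects below $\delta(\U)$.

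If $b$ is a cofinal branch of $\U$ and $\Q$ is a proper initial segment of the possibly illfounded model $\M^\U_b$, then $b=\Sigma(\U)$.
\end{lemma}

\begin{proof}
Let $c=\Sigma(\U)$. The $\Q$-structure $\Q(\U,c)$ exists, and it is a proper initial segment of $\M^\U_c$ unless $c$ drops. Both $\Q(\U,c)$ and $\Q$ are tame, sound above $\delta(\U)$, and project to or below $\delta(\U)$. Their comparison is therefore above $\delta(\U)$, and one is an initial segment of the other. By minimality, $\Q$ is an initial segment of $\Q(\U,c)$.

If $c$ drops, then $\M^\U_c$ is unsound. So in either case $\Q$ is a proper initial segment of $\M^\U_c$. The counterexample now lies in the wellfounded parts of both branch models, and $b=c$ by \cite[6.10]{Outline}.
\end{proof}

\section{Chang structures: basic facts}

\begin{lemma}\label{jumps}
Under either hypothesis of Theorem \ref{main}, the Chang cardinals are unbounded in $\Lambda$.
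\end{lemma}

\begin{proof}
Let $\kappa_j=\aleph_j$ in case $(i)$, and $\kappa_j=\aleph_{\omega+j}$ in case $(ii)$. Suppose that $\kappa_j$ is not Chang for any $j\ge j_0$, where $j_0\ge3$. Form a Skolemized structure on $\Lambda$ that incorporates:
\begin{itemize}
\item a counterexample to $(\kappa_{j+1},\kappa_j)\chang(\aleph_{m+1},\aleph_m)$, whenever $j\ge j_0$, $2\le m<\omega$ and $\aleph_m<\kappa_j$;
\item bijections between the ordinals below $\Lambda$ and their cardinalities;
\item in case $(i)$, a witness that $\aleph_j$ is not J\'onsson, for each $j$.
\end{itemize}
Let $X$ be a substructure given by the hypothesis. Each proper initial segment of $X\cap\kappa_{j+1}$ injects into $X\cap\kappa_j$. So for large $j$ we have $|X\cap\kappa_j|=\aleph_{m(j)}$ with $m(j)$ finite and $m(j+1)\le m(j)+1$. The function $m$ is unbounded because $|X|=\aleph_\omega$.

Also $\aleph_{m(j)}<\kappa_j$ for large $j$. In case $(i)$ this holds because equality implies $\kappa_j\subset X$. Any large $j$ with $m(j+1)=m(j)+1$ now contradicts the choice of the counterexamples.
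\end{proof}

\begin{definition}
A pair of regular cardinals $(\lambda,\rho)$ with $\aleph_2\le\rho<\lambda$ is \emph{good} if $2^{\aleph_0}=\aleph_1$, $\rho^{\aleph_1}=\rho$, $|H_{\lambda^+}|=\lambda^+$, and every structure on $H_{\lambda^+}$ has an elementary substructure $X$ with
\[
\rho\subset X,\qquad |X\cap\lambda|=\rho,\qquad |X|=\rho^+,\qquad {}^{\omega_1}X\subset X .
\]
\end{definition}

Such an $X$ is an element of $H_{\lambda^+}$. Hence a good pair remains good in every transitive model of $\ZFC$ that contains a bijection between $\lambda^+$ and $H_{\lambda^+}$.

The next proof follows \cite[Section 2]{Adolf}. The computation of the cofinality is due to Shelah.

\begin{lemma}\label{good}
Assume the $\GCH$. If $\rho$ witnesses that $\lambda=\theta^+$ is Chang, then $(\lambda,\rho)$ is good.
\end{lemma}

\begin{proof}
Let $\mathfrak A$ be a structure on $H_{\lambda^+}$. Choose $X\prec H_{\lambda^{++}}$ containing $\mathfrak A$, with $|X|=|X\cap\lambda^+|=\rho^+$ and $|X\cap\lambda|=\rho$. For $z\subset\theta$ of size $\rho$, let
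\[
X[z]=\{f(s): f\in X \text{ is a function on }\theta^{<\omega},\ s\in z^{<\omega}\}.
\]
This is an elementary substructure containing $X\cup z$. Since $\lambda^\theta=\lambda$, only $\rho$ functions from $\theta^{<\omega}$ to $\lambda$ belong to $X$. So $|X[z]\cap\lambda|=\rho$.

As $\theta^{\aleph_1}=\theta$, the $\omega_1$-sequences from $\theta$ are coded by ordinals below $\theta$. As $\rho^{\aleph_1}=\rho$, we can add the codes of all $\omega_1$-sequences from $X\cap\theta$ in one step. After $\omega_2$ steps we may assume that $\rho\subset X$ and ${}^{\omega_1}(X\cap\theta)\subset X$. The order type of $X\cap\lambda^+$ is $\rho^+$, since its proper initial segments have size at most $\rho$.

We claim that $\cof(X\cap\lambda)=\rho$. Suppose that it is smaller. Fix in $X$ an almost disjoint family $\langle x_\alpha:\alpha<\lambda^+\rangle$ of unbounded subsets of $\lambda$. Write $X\cap\lambda$ as an increasing union of sets $s_\xi$, $\xi<\rho$, of size less than $\rho$. For each $\alpha\in X\cap\lambda^+$, some $s_\xi\cap x_\alpha$ is cofinal in $X\cap\lambda$. One $\xi$ serves $\rho^+$ many $\alpha$; let $\beta\in X\cap\lambda^+$ lie above $\rho$ many of them. In $X$ there is a function choosing pairwise disjoint tails of the sets $x_\alpha$, $\alpha<\beta$. Then $s_\xi$ meets $\rho$ pairwise disjoint sets, a contradiction.

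Thus $\omega_1$-sequences from $X\cap\lambda^+$ and from $X\cap\lambda$ are bounded in these sets. Bijections in $X$ reduce them to sequences from $X\cap\theta$. So $X\cap H_{\lambda^+}$ is as required.
\end{proof}

\begin{lemma}\label{embedding}
Let $(\lambda,\rho)$ be good, let $\Theta>\lambda^+$ be regular, and let $p\in H_\Theta$. There is an elementary $\pi:H\to H_\Theta$ with $p\in\ran(\pi)$ such that:
\begin{itemize}
\item $H$ is transitive, $|H|=\rho^+$ and ${}^{\omega_1}H\subset H$;
\item $\delta=\crit(\pi)$ satisfies $\rho<\delta<\rho^+$ and $\pi(\delta)=\rho^+$;
\item $\pi(\rho^+)=\lambda^+$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $Z\prec H_\Theta$ of size $\lambda^+$, closed under $\omega_1$-sequences, with $H_{\lambda^+}\cup\{p\}\subset Z$. Let $b:H_{\lambda^+}\to Z$ be a bijection. Consider a structure on $H_{\lambda^+}$ that includes the pullback of $(Z,\in,p,\rho,\lambda)$ under $b$, the parts of $b$ and $b^{-1}$ that map within $H_{\lambda^+}$, and the map $s\mapsto b^{-1}(b\circ s)$ on $\omega_1$-sequences.

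Let $X$ be a substructure given by goodness. Then $b[X]\prec H_\Theta$ is closed under $\omega_1$-sequences, and $b[X]\cap H_{\lambda^+}=X$. Let $\pi$ be the inverse of its transitive collapse.
\end{proof}

We call such a map $\pi$ \emph{good}. If $a\in\ran(\pi)$ is a bounded subset of $\rho^+$, then $\sup a<\delta$ and $\pi(a)=a$. Since $H$ is countably closed and $\pi$ fixes all countable premice, $H$ is correct about countable iterability.

\section{A tree for a missing mouse}

Fix a language, and enumerate its formulas as $\langle\varphi_i:i<\omega\rangle$ so that the free variables of $\varphi_i$ are among $v_0,\ldots,v_i$. For a structure $B$ and a sequence $e$ from $B$ of length at most $\omega$, let $x^B_e$ be the binary sequence of the same length given by
\[
x^B_e(i)=1\iff B\models\varphi_i(e(0),\ldots,e(i)).
\]
Let $T$ be a tree on $2\times Y$, for some set $Y$. A countable structure $B$ is \emph{$T$-certified} if $x^B_e\in p[T]$ for some surjection $e:\omega\to B$.

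\begin{lemma}\label{tree}
Let $\pi:H\to H_\Theta$ be good for $(\lambda,\rho)$, and let $M$ be any structure of size at most $\rho$. There is a tree $T\in H$ with $|T|^H<\rho^+$ such that:
\begin{itemize}
\item[$(a)$] $M$ is $T$-certified in every generic extension of $V$ in which it is countable.
\item[$(b)$] Let $\psi:\bar H\to H$ be elementary, with $\bar H$ countable and transitive and $\psi(\bar T)=T$. Then every $\bar T$-certified structure in $V$ embeds elementarily into $M$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $D$ be the set of $x\in 2^\omega$ that are not of the form $x^M_e$ for any $e:\omega\to M$. For $x\in D$, the tree
\[
R_x=\{s\in M^{<\omega}: x^M_s\subset x\}
\]
is wellfounded. Let $r_x$ be its rank function. Since $|M|\le\rho$ and $|D|\le\aleph_1$, all these ranks lie below a single $\xi<\rho^+$.

The closure of $H$ implies that $D\in H$, and that $H$ computes the set ${}^D\xi$ correctly. Let $T$ consist of the pairs $(t,\langle f_i:i<k\rangle)$, where $t\in 2^k$ and $f_i\in{}^D\xi$, such that
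\[
f_{i+1}(x)<f_i(x)\quad\text{whenever } i+1<k \text{ and } t\restr(i+1)\subset x\in D.
\]
This definition mentions only $D$ and $\xi$, so $T\in H$. As $|T|\le\rho^{\aleph_1}=\rho$, we have $|T|^H<\rho^+$.

For $s\in M^{<\omega}$, let $f_s(x)=r_x(s)$ if $s\in R_x$, and $f_s(x)=0$ otherwise. For any $e:\omega\to M$ in any generic extension, $(x^M_e,\langle f_{e\restr i}:i<\omega\rangle)$ is a branch of $T$. This proves $(a)$.

For $(b)$, let $e:\omega\to B$ be onto with $x=x^B_e\in p[\bar T]$. Applying $\psi$ pointwise gives a branch $(x,\langle f_i:i<\omega\rangle)$ of $T$. If $x$ were in $D$, then $\langle f_i(x):i<\omega\rangle$ would be strictly decreasing. So $x=x^M_{e'}$ for some $e':\omega\to M$, and $e(i)\mapsto e'(i)$ is an elementary embedding.
\end{proof}

If $T$ is countable in an extension $H[g]$, then being $T$-certified is $\Sigma^1_1$ in a real of $H[g]$. Our first application is mouse reflection.

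\begin{lemma}\label{reflection}
Let $(\lambda,\rho)$ be good and $n<\omega$. If $M_n^\#(a)$ exists for all bounded $a\subset\rho^+$, then $M_n^\#(A)$ exists for all bounded $A\subset\lambda^+$.
\end{lemma}

\begin{proof}
Take a good $\pi:H\to H_\Theta$ with $\pi(a)=A$ for some $a$. Then $a$ is bounded in $\rho^+$. Let $M=M_n^\#(a)$. It suffices to show that $M\in H$, because then $H\models M=M_n^\#(a)$, and so $\pi(M)=M_n^\#(A)$.

Let $T$ be given by Lemma \ref{tree} for $M$. Let $g$ be $V$-generic for $\col(\omega,\pi^{-1}(\lambda))$, so that $T$ and $a$ are countable in $H[g]$. Let $\mathcal C$ be the class of $T$-certified structures, in the language of premice, whose base is that of $a$. In the codes, $\mathcal C$ is $\Sigma^1_1$ in a real of $H[g]$. It contains $M$ in $V[g]$, so it is nonempty in $H[g]$.

In $H[g]$, any two members of $\mathcal C$ have the same theory with parameters from the base. Otherwise some condition forces the opposite. Take a countable elementary $\psi:\bar H\to H$ with the relevant objects in its range, and in $V$ an $\bar H$-generic filter through the preimage of that condition. This gives two $\bar T$-certified structures over $\bar a=\psi^{-1}(a)$ with different theories. By Lemma \ref{tree}$(b)$ both are isomorphic to $M_n^\#(\bar a)$, a contradiction.

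The statement just proved is $\Pi^1_1$, so it holds in $V[g]$. Hence the theory of $M$ with parameters from the base belongs to $H[g]$. It also belongs to $V$, over which $g$ is generic, so it belongs to $H$. This theory determines $M$.
\end{proof}

\section{Towards one more Woodin cardinal}

This section proves the following.

\begin{proposition}\label{step}
Suppose that $(\lambda,\rho)$ is good and that $M_n^\#(x)$ exists for every set of ordinals $x$. Then $M_{n+1}^\#(a)$ exists for every bounded $a\subset\rho^+$.
\end{proposition}

Suppose that this fails for $a$, and let $K=K(a)$. Fix a singular strong limit $\sigma^*>\lambda^+$ of uncountable cofinality, and a regular $\Theta_0>(\sigma^*)^{++}$. For a large $\Theta$, take a good $\pi:H\to H_\Theta$ with $a$, $\sigma^*$ and $K||\Theta_0$ in its range. Let $\delta=\crit(\pi)$, $\pi(\sigma)=\sigma^*$ and $\pi(W)=K||\Theta_0$. Then $\sigma>\rho^+$, and Fact \ref{K}$(a)$ gives
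\begin{equation}\label{cover}
(\sigma^+)^W=(\sigma^+)^H .
\end{equation}
We will contradict this equation.

Let $\T$ be the tree of Fact \ref{MSS}; we omit the superscript $\T$. The lengths of its extenders are successor cardinals of $W$. They are at least $\delta$, because $W||\delta=K||\delta$. Let $\gamma$ be least with $\lh(E_\gamma)>\sigma$, or the last index of $\T$ if there is none. Then $\gamma\le\sigma$. Put
\[
\ell_\beta=\lh(E_\beta)\ \text{ for }\beta<\gamma,\qquad \ell_\gamma=(\sigma^+)^W .
\]
For every $\beta\le\gamma$, the ordinal $\ell_\beta$ is a cardinal of $W$, and $\M_\beta||\ell_\beta=W||\ell_\beta$.

We first show that only a small part of $K$ matters.

\begin{lemma}\label{lengths}
\begin{itemize}
\item[$(a)$] $\ell_0<(\delta^+)^K$.
\item[$(b)$] Suppose that $0<\beta\le\gamma$ and $[0,\beta]_\T$ does not drop. Let $\kappa=\crit(\iota_{0,\beta})$. Then $(\kappa^+)^K\le\ell_0$, we have $\lh(E_\alpha)<\iota_{0,\beta}(\kappa)$ for all $\alpha<\beta$, and $\ell_\beta\le\iota_{0,\beta}((\kappa^+)^K)$.
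\end{itemize}
\end{lemma}

\begin{proof}
$(a)$ Suppose that $(\delta^+)^K<\ell_0$. Then $(\delta^+)^K=(\delta^+)^W$, and $\nu(E_0)>\delta$ if $E_0$ exists. So Fact \ref{MSS}$(b)$ applies to $\eta=\delta$ with $\beta=0$. The resulting map $\pi^*:K\to S$ has critical point $\delta$ and sends it to $\rho^+$. This contradicts Fact \ref{K}$(b)$.

Hence $\ell_0\le(\delta^+)^K\le\rho^+<\sigma$. It follows that $\ell_0=\lh(E_0)$. An index of $K$ is not a cardinal of $K$, so the first inequality is strict.

$(b)$ The first extender on $[0,\beta]_\T$ has critical point $\kappa<\nu(E_0)$ and is total on $K$. So $(\kappa^+)^K\le\ell_0$, and $\kappa<\delta$ by $(a)$. We prove the other two assertions by induction on $\beta$. Put $\eta=\iota_{0,\beta}(\kappa)$.

Let $F$ be an extender on $[0,\beta]_\T$, applied to $\M_\alpha$. Then $\crit(F)\le\iota_{0,\alpha}(\kappa)$. This is clear for $\alpha=0$. For $\alpha>0$ it holds because $\crit(F)$ is a cardinal of $\M_\alpha$ below $\ell_\alpha$, and $\ell_\alpha\le\iota_{0,\alpha}((\kappa^+)^K)$ by induction. Now $\lh(F)$ is less than the image of $\crit(F)$ under the ultrapower map, so $\lh(F)<\eta$. Every $E_\alpha$ with $\alpha<\beta$ is at most as long as some such $F$. So $\lh(E_\alpha)<\eta$ for all $\alpha<\beta$, and in particular $\eta>\delta$.

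Suppose that $(\eta^+)^{\M_\beta}<\ell_\beta$. Then $\eta$ is a cardinal of $W$, we have $(\eta^+)^{\M_\beta}=(\eta^+)^W$, and $\nu(E_\beta)>\eta$ if $E_\beta$ exists. So $\beta$ is the index associated with $\eta$ in Fact \ref{MSS}$(b)$. The map $j=\pi^*\circ\iota_{0,\beta}:K\to S$ has critical point $\kappa$, and $j(\kappa)=\pi(\eta)$ is a cardinal of $K$. This again contradicts Fact \ref{K}$(b)$.
\end{proof}

Choose $\tau$ with $\ell_0<\tau<\rho^+$ and $K||\tau\preceq K||(\delta^+)^K$, allowing equality. Put $M=K||\tau$. This is a countably iterable premouse of size $\rho$. It satisfies $\ZFC^-$, has a largest cardinal, and has no Woodin cardinals.

\begin{lemma}\label{small}
There is a normal tree $\T^M$ on $M$ of length $\gamma+1$, with the same extenders and tree order as $\T\restr(\gamma+1)$, whose $\beta$-th model agrees with $W$ below $\ell_\beta$ for all $\beta\le\gamma$.
\end{lemma}

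\begin{proof}
We show by induction on $\beta$ that the two trees have the same drops, and that their $\beta$-th models are related as follows. If $[0,\beta]_\T$ drops, they are equal. If $\beta>0$ and $[0,\beta]_\T$ does not drop, they agree below $\iota_{0,\beta}((\kappa^+)^K)$, which is a cardinal in both; here $\kappa=\crit(\iota_{0,\beta})$.

An extender applied at the root is either total on both $K$ and $M$, or causes a drop to a level of $K$ below $(\delta^+)^K$. That level is definable from $\ell_0$ and the critical point, so it is a level of $M$.

Along a nondropping branch, Lemma \ref{lengths}$(b)$ shows that the two models are the ultrapowers of $K$ and of $M$ by one extender, with critical point $\kappa$ and length $\iota_{0,\beta}(\kappa)$. The ultrapower of $M$ embeds into $\iota_{0,\beta}(M)$, so it is wellfounded. The required agreement holds because $K$ and $M$ agree below their common cardinal $(\kappa^+)^K$. By the same lemma, $\ell_\beta$ is at most the image of this cardinal. So if $\beta<\gamma$, then $E_\beta$ lies in the common part, and so does any level to which a later extender applied at $\beta$ drops. This continues the induction.
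\end{proof}

We now describe, inside $H$, a family of trees that includes $\T^M$. Let $T\in H$ be given by Lemma \ref{tree} for $M$. For a limit cardinal $\xi$ of $W$ with $\sup a<\xi\le\sigma$, let $\Q(\xi)$ be the least level of $W$ of height at least $\xi$ over which a counterexample to the Woodinness of $\xi$ is definable. It exists because $W$ has no Woodin cardinals, and its height is less than $(\xi^+)^W$. Fix $R=W||\zeta$, with $\sigma<\zeta<(\sigma^+)^W$, having all $\Q(\xi)$ as proper initial segments.

\begin{definition}
A \emph{candidate} for $(T,R,\sigma)$ is a putative normal tree $\U$ such that:
\begin{itemize}
\item $\U$ has successor length at most $\sigma+1$, and its models are countable but possibly illfounded;
\item the first model of $\U$ is $T$-certified and has the same base as $R$;
\item for every limit $\beta<\lh(\U)$ there is a limit cardinal $\xi\le\sigma$ of $R$ such that $\M(\U\restr\beta)\cong R||\xi$ and $\Q(\xi)$ is isomorphic to a proper initial segment of $\M^\U_\beta$.
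\end{itemize}
\end{definition}

Let $g$ be $V$-generic for $\col(\omega,\sigma)$. The objects $T$, $R$ and $\sigma$ are coded by a real $z\in H[g]$. Since no wellfoundedness is demanded of the models, being a candidate is $\Sigma^1_1(z)$ in the codes.

\begin{lemma}\label{true}
In $V[g]$, the tree $\T^M$ is a candidate.
\end{lemma}

\begin{proof}
Its models are countable in $V[g]$, and $M$ is $T$-certified by Lemma \ref{tree}$(a)$. Let $\beta\le\gamma$ be a limit, and put $\xi=\delta(\T\restr\beta)$. Then $\xi\le\sigma$ is a limit cardinal of $W$, and $\M(\T\restr\beta)=W||\xi$. Also $\ell_\beta\ge(\xi^+)^W$. By Lemma \ref{small}, $\Q(\xi)$ is a proper initial segment of the $\beta$-th model.
\end{proof}

\begin{lemma}\label{wf}
In $H[g]$, every model of every candidate is wellfounded.
\end{lemma}

\begin{proof}
Suppose that some condition forces the opposite. Take a countable elementary $\psi:\bar H\to H$ with this condition in its range and $\psi(\bar T,\bar R,\bar\sigma)=(T,R,\sigma)$. In $V$, choose an $\bar H$-generic filter through the preimage of the condition. We obtain in $V$ a candidate $\U$ for $(\bar T,\bar R,\bar\sigma)$ with an illfounded model.

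By Lemma \ref{tree}$(b)$, the first model $P$ of $\U$ embeds elementarily into $M$. So $P$ has an $(\omega_1+1)$-strategy $\Sigma$ and satisfies the hypotheses of Lemma \ref{branch}. The levels of $\bar R$ embed into levels of $K$ by $\pi\circ\psi$, so they are iterable as well.

We show by induction that $\U$ is by $\Sigma$. There is no choice to be made at successor steps. At a limit $\beta$, the $\Q$-structure from $\bar R$ is a proper initial segment of $\M^\U_\beta$, so Lemma \ref{branch} gives $[0,\beta)_\U=\Sigma(\U\restr\beta)$. Hence all models of $\U$ are wellfounded, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Let $B$ be the set of reals that code the ordering of the ordinals of the last model of some candidate. It is $\Sigma^1_1(z)$. By Lemma \ref{wf}, in $H[g]$ it consists of wellorders. By $\Sigma^1_1$-boundedness there is an ordinal
\[
\xi<\omega_1^{H[g]}=(\sigma^+)^H
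\]
that does not embed into any member of $B\cap H[g]$. This assertion is $\Pi^1_1$ in $z$ and a code for $\xi$, so it holds of $B$ in $V[g]$.

By Lemma \ref{true}, the last model of $\T^M$ has height less than $\xi$. By Lemma \ref{small}, its height is at least $\ell_\gamma=(\sigma^+)^W$. So $(\sigma^+)^W<(\sigma^+)^H$, contradicting \eqref{cover}.
\end{proof}

\section{Towards projective determinacy}

Proposition \ref{step} requires the whole universe to be closed under $M_n^\#$, whereas Lemma \ref{reflection} gives closure only below $\lambda^+$. We will apply the proposition in an inner model, which a larger Chang cardinal provides. The induction starts with sharps.

\begin{lemma}\label{sharps}
If $(\lambda,\rho)$ is good, then $A^\#$ exists for all bounded $A\subset\lambda^+$.
\end{lemma}

\begin{proof}
Let $a\subset\rho^+$ be bounded, and take a good $\pi$ with $a$ in its range. It restricts to an elementary map $L_{\rho^+}[a]\to L_{\lambda^+}[a]$ whose critical point lies above $\sup a$ and below the cardinal $\rho^+$. By Kunen's theorem, $a^\#$ exists. Now apply Lemma \ref{reflection}.
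\end{proof}

Suppose that $M_n^\#(x)$ exists for all bounded $x\subset\lambda^+$. Let $J$ be the class of pairs $(x,t)$ such that $t$ belongs to the theory of $M_n^\#(x)$ with parameters from the base. For $\alpha\le\lambda^+$ put $N_\alpha(A)=L_\alpha[A,J]$.

\begin{lemma}\label{zfc}
Suppose that $(\lambda,\rho)$ is good and that $M_n^\#(x)$ exists for all bounded $x\subset\lambda^+$. Then for every bounded $A\subset\lambda^+$, the model $N_{\lambda^+}(A)$ satisfies $\ZFC$ and contains $M_n^\#(x)$ for each of its sets of ordinals $x$.
\end{lemma}

\begin{proof}
If $\pi:H\to H_\Theta$ is good, then $H$ computes $M_n^\#$ correctly on its bounded subsets of $\rho^+$. So $\pi(N_{\rho^+}(a))=N_{\lambda^+}(\pi(a))$ for all such $a\in H$. It therefore suffices to show that $N=N_{\rho^+}(a)$ satisfies $\ZFC$ for every bounded $a\subset\rho^+$. As $\rho^+$ is regular, only the power set axiom needs proof.

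Let $\xi<\rho^+$. Take a good $\pi$ with $a$ and $\xi$ in its range, and let $\delta$ be its critical point. Then $N\subset H$. Every $y\subset\xi$ in $N$ satisfies $\pi(y)=y$, so it lies in $\ran(\pi)$. The least level of $N$ containing $y$ then has its index in $\ran(\pi)\cap\rho^+=\delta$. Hence $\mathcal P(\xi)\cap N\subset N_\delta(a)$, as needed.

Finally, for each set of ordinals $x$ in $N_{\lambda^+}(A)$, this model contains the theory of $M_n^\#(x)$ and can decode it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{short}]
By Lemma \ref{good} there are $\rho_i$ such that each pair $(\lambda_i,\rho_i)$ is good. We show by induction on $n\le k$ that $M_n^\#(A)$ exists for all bounded $A\subset\lambda_{k-n}^+$. The case $n=0$ is Lemma \ref{sharps}.

Assume the statement for some $n<k$. Write $\lambda'=\lambda_{k-n}$ and $(\lambda,\rho)=(\lambda_{k-n-1},\rho_{k-n-1})$. Let $A\subset\lambda^+$ code $H_{\lambda^+}$ together with an enumeration of it in order type $\lambda^+$. Since $\lambda^+\le\lambda'$, Lemma \ref{zfc} shows that $V'=N_{(\lambda')^+}(A)$ satisfies $\ZFC$. The pair $(\lambda,\rho)$ is good in $V'$.

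An $(\omega_1+1)$-strategy for a countable premouse has hereditary size at most $\aleph_2$, so it belongs to $V'$. It follows that $V'$ satisfies ``$M_n^\#(x)$ exists for every set of ordinals $x$''. It also follows that $V'$ is correct about countable iterability for premice in $H_{\lambda^+}$.

Proposition \ref{step}, applied in $V'$, now shows that $M_{n+1}^\#(a)$ exists in $V$ for all bounded $a\subset\rho^+$. Lemma \ref{reflection} extends this to all bounded subsets of $\lambda^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Given $k$ and a bounded $A\subset\Lambda$, Lemma \ref{jumps} provides $k+1$ Chang cardinals above $\sup A$. By Theorem \ref{short}, $M_k^\#(A)$ exists.

Closure of $H_\Lambda$ under all the operators $M_k^\#$ is preserved by forcing of size less than $\Lambda$ \cite{CMI}. By the theorems of Martin, Steel and Woodin, the existence of $M_k^\#(x)$ for all $k$ and all reals $x$ implies projective determinacy; see \cite{MSW}.
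\end{proof}

\section{Open Questions}

The $\GCH$ was used to make Chang structures closed under $\omega_1$-sequences, and to bound the size of the set $D$ in Lemma \ref{tree}. Both that lemma and Fact \ref{MSS} depend on closure.

\begin{question}
Does Theorem \ref{main} hold without assumptions on cardinal arithmetic?
\end{question}

Each step of our induction uses up one Chang cardinal. The reason is that the boundedness argument needs a singular cardinal above $\lambda^+$ at which $K$ satisfies weak covering.

\begin{question}
Assume the $\GCH$ and $(\aleph_4,\aleph_3)\chang(\aleph_3,\aleph_2)$. Does projective determinacy hold?
\end{question}

Lemma \ref{tree} applies to arbitrary structures, and so to hybrid mice. To continue past the projective sets, one would also have to extend iteration strategies from countable trees to trees of size $\rho$.

\begin{question}
Assume the $\GCH$ and that $\aleph_\omega$ is J\'onsson. Does the Axiom of Determinacy hold in $L(\mathbb R)$?
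\end{question}

\end{document}
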